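\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defin}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\D}{\mathscr D}
\newcommand{\R}{\mathbb R}
\newcommand{\II}{\mathrm{II}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The Weyl problem for signature changing metrics]{On the Weyl problem and the global behavior of geodesics for signature changing metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Weyl problem for smooth ovaloids in three-dimensional Minkowski space. A signature changing metric on the sphere is induced on an ovaloid if and only if it degenerates transversely along two circles bounding Riemannian discs, has negative curvature elsewhere, and allows geodesics to enter each parabolic point in only one direction. The ovaloid is unique up to a motion. We also describe the geodesics of these metrics, with no symmetry assumed: all geodesics outgoing from a parabolic point come back to the degeneracy curve, except for exactly two.
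\end{abstract}

\maketitle

\section*{Introduction}

This paper deals with two-dimensional metrics whose signature changes along a curve of {\it parabolic} points. The basic examples live on {\it ovaloids} in Minkowski space $\R^3_1$, that is, on smooth closed surfaces with definite second fundamental form. An ovaloid consists of two Riemannian caps and a Lorentzian belt.

Near a generic parabolic point, geodesics are well understood \cite{Rem09,Rem15,RT,PR}. They can enter the point only in certain {\it admissible} directions, one of which is isotropic. Their global behavior was studied on ellipsoids by Genin, Khesin and Tabachnikov \cite{GKT}, and in metrics with a group of symmetries by Remizov \cite{Rem15}. Both works rely on a first integral.

We start from two points made in \cite{Rem15}. The first is a question: does a given geodesic outgoing from a parabolic point come back to the degeneracy curve? The second is an observation: convexity of a surface at a parabolic point can be read off from its geodesics, since it corresponds to uniqueness of the admissible direction. This suggests a global problem:
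\textit{which signature changing metrics are induced on ovaloids, and does the metric determine the ovaloid?}
We solve this problem, and we answer the first question for all the metrics that occur.

In Euclidean space, the corresponding problem was posed by Weyl and solved in the smooth category by Nirenberg \cite{Nir} and Pogorelov \cite{Pog}. In Lorentzian spaces, there are global theorems for smooth spacelike surfaces \cite{Sch96,LS}, and local theorems for real analytic surfaces of mixed type \cite{Honda}. The closest earlier result is Schlenker's characterization of the metrics on compact convex polyhedra in $\R^3_1$ \cite{Sch01}. We know of no earlier solution for smooth ovaloids.

Two difficulties are absent from the Euclidean case. The Lorentz group is not compact, so a bound for the metric gives no evident bound for the surface or its first derivatives. Moreover, the curvature, the unit normal and the Christoffel symbols are infinite on the parabolic circles.

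\medskip

Section~\ref{S1} introduces metrics of {\it convex type} and shows that each of them can be deformed, within this class, to the metric of a round sphere in $\R^3_1$.

Section~\ref{S2} is local. We write the Gauss--Codazzi equations in a form that is regular at parabolic points, and we recall three classical facts about elliptic systems.

Section~\ref{S3} contains the main result, Theorem~\ref{Main}: the metrics of convex type are exactly those of ovaloids, and the ovaloid is unique. We follow Weyl's continuity method. The openness step is Nirenberg's, the uniqueness proof is the index argument of Cohn-Vossen and Hopf, and the estimate away from parabolic points is Heinz's. What is new is a bound for the size of the ovaloid and the estimate across the parabolic circles. The latter rests on a Codazzi equation whose quadratic term is bounded on one side.

In Section~\ref{S4} we prove that the picture found in \cite{Rem15} for the round sphere persists on every ovaloid. The belt contains a unique closed geodesic. Two geodesics from each parabolic point wind onto it, and all the others end on the degeneracy curve.

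\section{Metrics of convex type}\label{S1}

\subsection{Definitions}

Let $Q$ be the two-dimensional sphere. A {\it metric} on $Q$ is a $C^\infty$ symmetric tensor field, written in local coordinates $(x,y)=(x^1,x^2)$ as
$$
g=a\,dx^2+2b\,dx\,dy+c\,dy^2 .
$$
Put $\Delta=ac-b^2$ and $\D=\{\Delta=0\}$. Points of $\D$ are called parabolic. Such a point is {\it transverse} if $d\Delta\ne0$ there and the kernel of $g$ is transversal to $\D$. A nonzero vector $\xi$ is spacelike, isotropic or timelike if $g(\xi,\xi)$ is positive, zero or negative. (In \cite{Rem15} the first and last names are interchanged.) Outside $\D$, let $K$ be the Gaussian curvature, and put $\kappa=-K\Delta^2$.

Geodesics satisfy $g_{kl}\ddot x^l+\Gamma_{ij,k}\dot x^i\dot x^j=0$, where the Christoffel symbols of the first kind $\Gamma_{ij,k}$ are smooth everywhere. Suppose that $\pa_2$ spans the kernel of $g$ at a transverse parabolic point, and put
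$$
P_{ij}=-\Gamma_{ij,2}.
$$
At this point the second geodesic equation reduces to $P_{ij}\dot x^i\dot x^j=0$. The admissible directions of \cite{Rem15} are the isotropic direction $\pa_2$ and the null directions of $P$. Since $P_{22}\neq0$, the admissible direction is unique if and only if $P$ is definite. The form $P$ is essentially the intrinsic second fundamental form of Kossowski \cite{Kos}.

\begin{defin}
A metric $g$ on $Q$ is of convex type if:
\begin{itemize}
\item[(A)] $\D$ consists of two disjoint circles $\D_0,\D_1$ of transverse parabolic points, and $g$ is positive definite on the two discs of $Q\setminus\D$;
\item[(B)] $K<0$ on $Q\setminus\D$, and each parabolic point has only one admissible direction.
\end{itemize}
\end{defin}

Under (A), the open annulus $L$ between $\D_0$ and $\D_1$ is Lorentzian.

Equip $\R^3_1$ with the form $\ip XX=X_1^2+X_2^2-X_3^2$. A {\it motion} is any affine isometry of $\R^3_1$. For a map $r\colon Q\to\R^3_1$, denote partial derivatives by subscripts and put
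$$
h_{ij}=\pm\det(r_1,r_2,r_{ij}).
$$
We call a smooth map $r$ an {\it ovaloid} if $h$ is definite everywhere, and we choose the sign so that $h>0$. By Hadamard's theorem, $r$ is then an embedding onto the boundary of a convex body, and its Euclidean Gauss map is a diffeomorphism.

Let $g=\ip{dr}{dr}$. Outside $\D$ there is a normal $N$ with $\epsilon:=\ip NN=-\operatorname{sign}\Delta$ and $\II_{ij}:=\ip{r_{ij}}N=h_{ij}/\sqrt{|\Delta|}$. The Gauss equation $K\Delta=\epsilon\det\II$ becomes
\begin{equation}\label{gauss}
\det h=\kappa .
\end{equation}
The quantities $\Delta,\kappa,h$ are densities. When necessary, we turn them into functions and tensors by means of a fixed area form.

\begin{theorem}\label{Nec}
The metric induced on an ovaloid is of convex type.
\end{theorem}

\begin{proof}
The tangent plane is Riemannian, degenerate or Lorentzian according as the Euclidean unit normal $n$ has $n_3^2>\frac12$, $n_3^2=\frac12$ or $n_3^2<\frac12$. This gives the two circles and the two discs. By \eqref{gauss}, $K<0$.

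At a parabolic point, let $\pa_2$ span the kernel of $g$. Then $r_2$ is orthogonal to the tangent plane, so $P_{ij}=-\ip{r_{ij}}{r_2}$ is a nonzero multiple of $h_{ij}$. Hence $P$ is definite. In particular, $\Delta_y=-2aP_{22}\ne0$, and the point is transverse.
\end{proof}

\subsection{Isotropic curves}

Assume (A). Let $y$ be a defining function of $\D_0$ that is positive on the side of $L$. Near $\D_0$ its level curves are spacelike. Choose $x\in\R/2\pi\mathbb Z$ constant on their orthogonal trajectories. On a {\it collar} $|y|\le\delta$ we get
\begin{equation}\label{diag}
g=a\,dx^2+c\,dy^2,\qquad a>0,
\end{equation}
with $c=0$ and $c_y<0$ for $y=0$. Everything said about this collar applies to $\D_1$ as well, and we decrease $\delta$ whenever convenient. We have
$$
P=\frac12\begin{pmatrix}a_y&-c_x\\-c_x&-c_y\end{pmatrix},\qquad
\kappa=\frac{ac}2(a_{yy}+c_{xx})-\frac c4(a_y^2+a_xc_x)-\frac a4(c_x^2+a_yc_y).
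$$
Thus $\kappa$ extends smoothly to $Q$, and $\kappa=a\det P$ on $\D$. Consequently, \emph{condition {\rm(B)} is equivalent to $\kappa>0$ on $Q$}. It implies $P>0$ on the collars.

In the variables $x$ and $\sigma=\sqrt y$, isotropic curves satisfy the smooth equations $dx/d\sigma=\pm2\sigma^2\sqrt{-c/(ay)}$. Since $L$ retracts onto the collar, they form two orientable foliations of $\overline L$, which are transversal to the boundary in these variables. Let $X,Y$ be tangent fields of the foliations, corresponding to the signs $+,-$ and entering $L$ along $\D_0$.

On the universal covering, let $u$ (respectively, $v$) be the $x$-coordinate of the point where the $X$-leaf (the $Y$-leaf) through a given point meets $\D_0$, if it does. Near $\D_0$, these are smooth functions of $(x,\sigma)$, and
\begin{equation}\label{uv}
u=x-\lambda\sigma^3+O(\sigma^4),\quad v=x+\lambda\sigma^3+O(\sigma^4),\quad
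\lambda=\tfrac23\sqrt{-c_y/a}\,\big|_{y=0}.
\end{equation}
In a connected part of $L$ adjoining $\D_0$ where both functions are defined, we have $Xv>0$, $Yu<0$, and
\begin{equation}\label{null}
g=e^{2\varphi}du\,dv,\qquad K=-4e^{-2\varphi}\varphi_{uv}.
\end{equation}
The function $\varphi$ extends continuously to $\D_0$, because $e^{2\varphi}=a/(u_xv_x)$.

\begin{lemma}\label{NoClosed}
A metric of convex type has no closed isotropic leaf in $L$.
\end{lemma}

\begin{proof}
Define a $1$-form $\omega$ on $L$ by $\nabla X=\omega\otimes X$. Multiplying $X$ by a nonvanishing function changes $\omega$ by an exact form. In positively oriented coordinates $(s,t)$ with $g=e^{2\varphi}(ds^2-dt^2)$, one may take $X=e^{-\varphi}(\pa_s+\pa_t)$. Then $\omega=\varphi_t\,ds+\varphi_s\,dt$ and $d\omega=-K\,dA$.

For a positively oriented essential spacelike circle $\Gamma$, the integral $I(\Gamma)=\int_\Gamma\omega$ is the first variation of length under the unit normal displacement toward $\D_1$. By Stokes' formula, $I(\Gamma_0)>I(\Gamma_1)$ whenever $\Gamma_0$ lies between $\D_0$ and $\Gamma_1$.

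Suppose that closed leaves exist. They are essential. They are also pairwise disjoint, since all intersections of an $X$-leaf with a $Y$-leaf have the same sign. By the Poincar\'e--Bendixson theorem, there is a closed leaf $\Gamma$ nearest to $\D_0$, say an $X$-leaf. The $X$-leaves from $\D_0$ spiral onto $\Gamma$, while all $Y$-leaves in between run from $\D_0$ to $\Gamma$.

Hence $v\to+\infty$ along each of these $X$-leaves. They therefore fill a cylinder with coordinates $s=(u+v)/2\in\R/2\pi\mathbb Z$ and $t=(v-u)/2\in(0,\infty)$. On the circle $t=\mathrm{const}$ we have $I=\frac d{dt}\int\varphi\,ds$. If this were always nonnegative, Jensen's inequality would make the area $\iint e^{2\varphi}ds\,dt$ infinite. So $I(\Gamma_0)<0$ for some circle $\Gamma_0$ between $\D_0$ and $\Gamma$.

The same argument started from $\D_1$ gives a circle $\Gamma_1$ beyond $\Gamma$ with $I(\Gamma_1)>0$. This is a contradiction.
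\end{proof}

\begin{lemma}\label{Adapted}
Let $g$ satisfy {\rm(A)} and have no closed isotropic leaf in $L$. Then a neighborhood of $\overline L$ has coordinates $x\in\R/2\pi\mathbb Z$ and $y$ in which $L=\{0<y<1\}$ and $g$ has the form \eqref{diag}.
\end{lemma}

\begin{proof}
By the Poincar\'e--Bendixson theorem, all leaves run from $\D_0$ to $\D_1$. The function $t_0=v-u$ on $\overline L$ vanishes exactly on $\D_0$, and $Xt_0,Yt_0>0$ in $L$. The analogous function $t_1$ for $\D_1$ has $Xt_1,Yt_1<0$. Thus $t=\log t_0-\log t_1$ is proper on $L$, and $Xt,Yt>0$.

Let $y_0,y_1$ be the defining functions on the two collars. Put
$$
y=\chi(t)+\beta(y_0)-\beta(y_1),
$$
extending each term by constants. Here $\beta'>0$ to the left of $\delta/2$ and $\beta'=0$ to the right, while $\chi'\ge0$ has compact support and is positive on a sufficiently large interval. Then $Xy,Yy>0$ in $L$, and near $\D_j$ the function $y$ is a regular function of $y_j$. So its level curves are regular and spacelike. Normalize $y$ by an affine change, and take $x$ constant on the orthogonal trajectories.
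\end{proof}

We call these coordinates {\it adapted}.

\subsection{Deformations}

Let $g_0$ be the metric induced on a Euclidean sphere in $\R^3_1$, and let $g$ be as in Lemma~\ref{Adapted}. Every diffeomorphism of a circle extends over the disc. So we can pull $g_0$ back to $Q$ in such a way that $g_0$ and $g$ have the same adapted coordinates near $\overline L$.

\begin{lemma}\label{Path}
The metric $g$ is conformal to a metric of convex type. If $g$ itself is of convex type, it is joined to $g_0$ by a smooth path $g_s$, $0\le s\le1$, of metrics of convex type with common adapted coordinates.
\end{lemma}

\begin{proof}
The metrics $\hat g_s=(1-s)g_0+sg$ satisfy (A) and have the same adapted coordinates. Multiplying a metric by $e^{2\psi}$ replaces $\kappa$ by $e^{6\psi}(\kappa+\Delta^2\Box\psi)$, where $\Box$ is the Laplace--Beltrami operator. The operator $\Delta^2\Box$ has smooth coefficients on $Q$. We construct one function $\psi$ with $\Delta^2\Box\psi>0$ on $Q$ for all $\hat g_s$.

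For a function $\psi_0(y)$ on a collar,
$$
\Delta^2\Box\psi_0=a^2\Bigl(c\,\psi_0''+\tfrac12\bigl(ca_y/a-c_y\bigr)\psi_0'\Bigr).
$$
On each collar let $\psi_0'$ be a bump function, positive exactly for $|y|<\delta$, with $y\psi_0''\le0$. Extend $\psi_0$ to $Q$ by constants. If $\delta$ is small, $\Delta^2\Box\psi_0$ is nonnegative on $Q$ and positive inside the collars.

Next choose $\psi_1\in C^\infty(Q)$ as follows outside the half-collars $|y|<\delta/2$. In $L$ put $\psi_1=-e^{ky}$, and in each disc put $\psi_1=e^{kz}$, where $z$ is a function without critical points. For large $k$ we have $\Box\psi_1>0$ outside the half-collars. Hence $\psi=\psi_0+\eps\psi_1$ is as required for small $\eps>0$.

For large $M$, all the metrics $e^{2M\psi}\hat g_s$ are of convex type. If $g$ is of convex type, then so is $\hat g_s$ for $s$ near $0$ and $1$. Take $g_s=e^{2M\chi(s)\psi}\hat g_s$, where $\chi\ge0$ vanishes at $0$ and $1$ and equals $1$ outside small neighborhoods of these points.
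\end{proof}

\section{Local properties of ovaloids}\label{S2}

For symmetric $2\times2$ matrices we write
$$
[S,T]=S_{11}T_{22}+S_{22}T_{11}-2S_{12}T_{12},\qquad
\curl T=(\pa_2T_{j1}-\pa_1T_{j2})_{j=1,2},
$$
and $\mathcal ST=\pa_2^2T_{11}-2\pa_1\pa_2T_{12}+\pa_1^2T_{22}$. For every $C^2$ map $r$, in the sense of distributions,
\begin{equation}\label{SV}
\ip{r_{11}}{r_{22}}-\ip{r_{12}}{r_{12}}=-\tfrac12\,\mathcal S\ip{dr}{dr}.
\end{equation}

\subsection{The structure equations}

Let $r$ be an ovaloid with metric $g$. Outside $\D$ we have
\begin{equation}\label{frame0}
r_{ij}=\Gamma^k_{ij}r_k+\epsilon\,\II_{ij}N,\qquad N_i=-g^{jk}\II_{ij}r_k,
\end{equation}
and the Codazzi equations $\nabla_2\II_{j1}=\nabla_1\II_{j2}$. The matrix $m=h/\sqrt\kappa$ has determinant $1$, so its inverse $(m^{ij})$ is linear in $m$. The Codazzi equations therefore take the form
\begin{equation}\label{cod0}
\pa_im^{ik}+\Lambda^k_{ij}m^{ij}=0,\qquad \Lambda^k_{ij}=\Lambda^k_{ji}.
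\end{equation}
Here the $\Lambda^k_{ij}$ are constant linear combinations of the $\Gamma^k_{ij}$ and the derivatives of $\log(\kappa/|\Delta|)$. In particular, $\Delta\Lambda^k_{ij}$ is smooth across $\D$ and depends only on $g$.

On a collar we use another frame. The plane $r_1^\perp$ is Lorentzian and contains $r_2$. For $y\ne0$, neither of its two isotropic lines is orthogonal to $r_2$, and for $y=0$ exactly one is. Hence the collar carries a unique smooth field $\eta$ with
$$
\ip\eta\eta=0,\qquad\ip\eta{r_1}=0,\qquad\ip\eta{r_2}=1 .
$$
For $y\neq0$ it equals $r_2/c\pm N/\sqrt{|c|}$. Put
$$
A_{ij}=\Gamma_{ij,1}/a,\qquad B_{ij}=\ip{r_{ij}}\eta,\qquad W=P+cB .
$$

\begin{lemma}\label{Struct}
On the collar, $h=\sqrt a\,W$, and
\begin{gather}
r_{ij}=A_{ij}r_1+B_{ij}r_2-W_{ij}\eta,\qquad \eta_i=-a^{-1}B_{i1}r_1-B_{i2}\eta,\label{frame1}\\
[B,P]+c\det B=f,\qquad f:=a\det A+\tfrac12\mathcal Sg,\label{G}\\
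\pa_2B_{11}-\pa_1B_{12}=-\det B+A_{12}B_{11}-A_{11}B_{12},\label{C1}\\
\pa_2B_{12}-\pa_1B_{22}=A_{22}B_{11}-A_{12}B_{12}.\label{C2}
\end{gather}
\end{lemma}

\begin{proof}
To check \eqref{frame1}, take scalar products with $r_1,r_2,\eta$. The Gram determinant of this frame is $-a$, so $h=\pm\sqrt a\,W$. The sign is $+$, because $W=P>0$ for $y=0$. By \eqref{frame1}, the left side of \eqref{SV} equals $a\det A+c\det B-[B,W]$, which gives \eqref{G}. Finally,
$$
\pa_2B_{j1}-\pa_1B_{j2}=\ip{r_{j1}}{\eta_2}-\ip{r_{j2}}{\eta_1},\qquad
\ip{r_{jk}}{\eta_i}=-A_{jk}B_{i1}-B_{jk}B_{i2},
$$
which gives \eqref{C1} and \eqref{C2}.
\end{proof}

\begin{lemma}\label{Reg}
Let $r\in C^{2,\theta}$, $0<\theta<1$, have definite form $h$. If $\ip{dr}{dr}$ is smooth (real analytic), then so is $r$.
\end{lemma}

\begin{proof}
Consider the system formed by \eqref{SV} and the two equations $\ip{r_{11}+r_{22}}{r_k}=\Gamma_{11,k}+\Gamma_{22,k}$. Its principal symbol at $\xi\ne0$ consists of the scalar products with
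$$
|\xi|^2r_1,\qquad|\xi|^2r_2,\qquad\xi_2^2r_{11}-2\xi_1\xi_2r_{12}+\xi_1^2r_{22}.
$$
These vectors are independent, since $h$ is definite. So the system is elliptic, even at parabolic points. A $C^{2,\theta}$ solution of a smooth (analytic) elliptic system of second order is smooth (analytic), see \cite[Ch.~6]{Mor}.
\end{proof}

\subsection{Three lemmas on elliptic systems}

We shall use the similarity principle \cite{Vek}. If a $C^1$ function $F$ on a plane domain satisfies $|\bar\pa F|\le C|F|$, then locally it is a holomorphic function times a continuous nonvanishing one.

\begin{lemma}\label{Hopf}
Let $m,T$ be smooth symmetric tensors on $Q$ with $m>0$ and $[T,m]=0$. If locally $|\curl T|\le C|T|$, then $T=0$.
\end{lemma}

\begin{proof}
The hypotheses do not depend on the coordinates. In an isothermal coordinate $\zeta$ of $m$, the function $F=T_{11}-iT_{12}$ satisfies $|\bar\pa F|\le C|F|$. Unless $T=0$, the quadratic differential $F\,d\zeta^2$ has only isolated zeros of positive order. But on the sphere the orders add up to $-4$.
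\end{proof}

\begin{lemma}\label{Hold}
Let $T,m$ be smooth symmetric matrices on the unit disc. Suppose that $C^{-1}\le m\le C$, and that $|T|$, $|\curl T|$ and $|[\pa_kT,m]|$, $k=1,2$, are at most $C$. Then $\|T\|_{C^\theta}\le C'$ on the disc of radius $\frac12$, where $\theta>0$ and $C'$ depend only on $C$.
\end{lemma}

\begin{proof}
The hypotheses give $|\pa_kT|^2\le-C_1\det\pa_kT+C_1$. The Jacobian matrix of the map $w=(T_{k1},T_{k2})$ differs from $\pa_kT$ by a bounded matrix, so $|Dw|^2\le-C_2\det Dw+C_2$. Thus, after a reflection, $w$ is a bounded $(K,K')$-quasiconformal map. Such maps obey the interior H\"older estimate of Morrey and Nirenberg \cite[Theorem~12.3]{GT}.
\end{proof}

The next lemma is a form of Heinz's estimate \cite{H56,H62}, which goes back to Lewy. We include a short proof.

\begin{lemma}\label{Heinz}
Let the coefficients $\Lambda$ range over a bounded subset of $C^\infty$ on the disc of radius $2$. Let $m>0$ be a smooth solution of \eqref{cod0} on the closed unit disc $\overline U$, with $\det m=1$ and $\int_U\tr m\le C$. Then $|m(0)|$ is bounded uniformly.
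\end{lemma}

\begin{proof}
Take a sequence $m_n,\Lambda_n$. We may assume that $\Lambda_n\to\Lambda$ smoothly. Let $F_n\colon\overline U\to(\overline U,m_n)$ be orientation preserving conformal diffeomorphisms with $F_n(0)=0$, and let $J_n$ be their Jacobians. Then $m_n^{ij}\circ F_n=J_n^{-1}\nabla F_n^i\cdot\nabla F_n^j$, and
$$
(\pa_1^2+\pa_2^2)F_n^k+(\Lambda_n)^k_{ij}(F_n)\,\nabla F^i_n\cdot\nabla F^j_n=0,\qquad
\int_U|\nabla F_n|^2=\int_U\tr m_n\le C.
$$
By the Courant--Lebesgue lemma, the homeomorphisms $F_n$ are equicontinuous on $\overline U$. Solutions of such a system have interior gradient bounds on discs where their oscillation is small \cite{H56}, and higher bounds follow from linear theory. So a subsequence converges to a solution $F$, uniformly on $\overline U$ and smoothly inside, and $F(U)\supset U$. It suffices to prove that the Jacobian $J$ of $F$ has no zeros.

Suppose that $J(\zeta_0)=0$. Near $F(\zeta_0)$ choose a function $p$ without critical points, whose level curves are geodesics of the connection $\Lambda$, such that $w=p\circ F$ is critical at $\zeta_0$. The $\Lambda$-Hessian of $p$ vanishes on $\ker dp$, so it is divisible by $dp$. Hence $|w_{\zeta\bar\zeta}|\le C|w_\zeta|$.

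By the similarity principle, either $w$ is constant near $\zeta_0$, or $\nabla w$ has an isolated zero of nonzero index there. The latter is impossible, as the functions $p\circ F_n$ have no critical points. So $J=0$ near $\zeta_0$. The zero set of $J$ is thus open and closed, and $J\equiv0$. By Sard's theorem, this contradicts $F(U)\supset U$.
\end{proof}

\section{The Weyl problem}\label{S3}

\subsection{Uniqueness and openness}

\begin{lemma}\label{Uniq}
Two ovaloids $r,\bar r$ with the same metric differ by a motion.
\end{lemma}

\begin{proof}
Put $T=(h-\bar h)/\Delta$. On the collars $T=(B-\bar B)/\sqrt a$, so $T$ is smooth on $Q$. From $\det h=\det\bar h$ we get $[T,h+\bar h]=0$. Subtract the Codazzi equations of the two surfaces, using \eqref{C1} and \eqref{C2} on the collars. This gives $|\curl T|\le C|T|$ locally, and $T=0$ by Lemma~\ref{Hopf}.

The frames of $r$ and $\bar r$ now have equal Gram matrices and satisfy the same linear systems \eqref{frame0}, \eqref{frame1}. So $\bar r$ is locally the image of $r$ under a motion. These motions agree on overlaps, because no open piece of an ovaloid is planar.
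\end{proof}

\begin{lemma}\label{Open}
The metrics induced on ovaloids form an open set in the $C^\infty$ topology.
\end{lemma}

\begin{proof}
We adapt the argument of \cite{Nir}. Let $\mathcal Y$ be the Banach space of symmetric tensors $q\in C^{1,\theta}$ with $\mathcal Sq\in C^\theta$ in local coordinates. A change of coordinates alters $\mathcal S$ only by a factor and by terms of order at most one. By \eqref{SV}, the map $r\mapsto\ip{dr}{dr}$ is a bounded quadratic map $C^{2,\theta}(Q,\R^3)\to\mathcal Y$. We claim that its derivative $\tau\mapsto2\ip{dr}{d\tau}$ at an ovaloid is onto.

Changing the sign of the third component of $\tau$ turns $\ip{dr}{d\tau}=q$ into the Euclidean equation $dr\cdot d\tau=q$. Let $n$, $m$, $D$ be the Euclidean unit normal, second fundamental form and induced connection, with $m>0$. In terms of $\xi_i=\tau\cdot r_i$ and $p=\tau\cdot n$, the equation reads
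\begin{equation}\label{lin}
\tfrac12(D_i\xi_j+D_j\xi_i)-p\,m_{ij}=q_{ij}.
\end{equation}
Modulo multiples of $m$, this is an elliptic system of Cauchy--Riemann type for $\xi$. Its cokernel consists of the smooth symmetric tensors with $T^{ij}m_{ij}=0$ and $D_iT^{ij}=0$. Lowering both indices with the area form and applying Lemma~\ref{Hopf}, we see that the cokernel vanishes. So \eqref{lin} has a solution $\xi\in C^{2,\theta}$, $p\in C^{1,\theta}$.

Now apply $\mathcal S$ to \eqref{lin}. Since $\mathcal S(\pa_i\xi_j+\pa_j\xi_i)=0$, we get $\mathcal S(pm)\in C^\theta$. This is an elliptic equation of second order for $p$, whence $p\in C^{2,\theta}$. The claim follows.

By the implicit function theorem for surjective derivatives, every smooth metric close to $\ip{dr}{dr}$ is induced by a map $C^{2,\theta}$-close to $r$. By Lemma~\ref{Reg}, this map is an ovaloid.
\end{proof}

\subsection{A priori estimates}

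Fix a path $g_s$ as in Lemma~\ref{Path}, and a finite atlas that includes the adapted coordinates. In this subsection, $r$ is any ovaloid inducing one of the metrics $g=g_s$. The letter $C$ denotes positive constants independent of $r$ and $s$. Norms and integrals refer to the coordinates.

In a collar, every geodesic $\gamma$ outside $\D$ satisfies
\begin{equation}\label{conc}
\frac{d^2|y|}{dt^2}=-\frac{P(\dot\gamma,\dot\gamma)}{|c|}<0 .
\end{equation}
Remove the strip $|y|<\eps$ from one of the Riemannian discs. The remaining closed disc $Q_\eps$ has negative curvature and, by \eqref{conc}, convex boundary. It is therefore a $\mathrm{CAT}(0)$ space. In particular, its geodesics are minimizing, and the nearest point projection onto a closed convex subset does not increase distances \cite[II.2.4, II.4.1]{BH}.

\begin{lemma}\label{Size}
After a motion, the body $\Omega$ bounded by $r(Q)$ lies between the Euclidean balls of radii $C^{-1}$ and $C$ centered at the origin.
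\end{lemma}

\begin{proof}
By John's theorem, after a translation $\mathcal E\subset\Omega\subset3\mathcal E$ for an ellipsoid $\mathcal E$ centered at the origin. Its positive quadratic form and the Minkowski form can be diagonalized simultaneously. So after a motion $\mathcal E=\{\sum X_i^2/l_i^2\le1\}$. We have to bound $l_1,l_2,l_3$ from both sides.

Put $z=X_3\circ r$, and consider the closed spacelike curve $\{z=0\}$. Its length is at least $4\max(l_1,l_2)$. The lines $x=\mathrm{const}$ are timelike in $L$, so $z$ is strictly monotone on them. Thus $x$ is injective on the part of the curve lying in $\overline L$. Since $g\le a\,dx^2$ there, this part has length at most $2\pi\max\sqrt a$.

In a Riemannian disc, $\nabla^2z=-X_3(N)\,\II$, and $X_3(N)\ne0$ because $N$ is timelike. So one of the functions $\pm z$, say $z$, is convex along geodesics. The set $Z=\{z\le0\}\cap Q_\eps$ is then convex. Let $q\in Q_\eps$ and $z(q)=0$. The geodesic leaving $q$ along $\nabla z$ is minimizing, so it reaches $\pa Q_\eps$. It makes an angle at least $\pi/2$ with every segment from $q$ in $Z$, so its endpoint projects to $q$. Hence the length of $\{z=0\}\cap Q_\eps$ does not exceed that of $\pa Q_\eps$, which is at most $2\pi\max\sqrt a$. Letting $\eps\to0$, we obtain $l_1,l_2\le C$.

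Next consider the section of $r(Q)$ by the plane $X_2=0$. This strictly convex curve has exactly two timelike arcs. Their total length is at least
$$
\oint|dX_3|-\oint|dX_1|\ge4l_3-12l_1 .
$$
On the other hand, $y$ is monotone on any timelike arc in $L$, so such an arc has length at most $\max\sqrt{|c|}$. Therefore $l_3\le C$.

Finally, Blaschke's affine isoperimetric inequality \cite{Schn} states that
$$
\Bigl(\int_Q(\det h)^{1/4}dx\,dy\Bigr)^2\le12\pi\operatorname{Vol}\Omega .
$$
By \eqref{gauss}, the left side depends only on $g$. So $l_1l_2l_3\ge C^{-1}$, and the lemma follows.
\end{proof}

\begin{lemma}\label{L1}
On each compact subset of $Q\setminus\D$ we have $\int|h|\le C$, where $C$ may depend on the subset.
\end{lemma}

\begin{proof}
Normalize $r$ as in Lemma~\ref{Size}, which does not change $h$. The function $\rho=\frac12\ip rr$ is bounded, and
$$
\pa_i\pa_j\rho-\Gamma^k_{ij}\pa_k\rho-g_{ij}=\epsilon\ip rN\,\II_{ij}.
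$$
The tangent planes miss the open ball of radius $C^{-1}$, and the Euclidean length of $N$ is at least $1$. Hence $|\ip rN|\ge C^{-1}$. Take the trace of the identity, multiply by a nonnegative cutoff function supported in a coordinate disc outside $\D$, and integrate by parts. The left side is then bounded. The right side has constant sign, and its absolute value dominates $C^{-1}\tr\II$.
\end{proof}

The next lemma is the main step. On a collar put $e=|\det B|$.

\begin{lemma}\label{Energy}
If $\delta$ is small enough, then on the collar
\begin{equation}\label{Bbound}
|B|\le C\bigl(1+\sqrt e+|y|e\bigr),\qquad\int e\le C .
\end{equation}
Moreover, let $U_\varrho$ be a disc of small radius $\varrho$ centered on $\D$. Then
\begin{equation}\label{noconc}
\int_{U_\varrho}e\le\frac C{|\log\varrho|}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta_1,\beta_2$ be the eigenvalues of $B$ relative to $P$, and put $f_1=f/\det P$. The inequality $W>0$ means that $1+c\beta_i>0$. Equation \eqref{G} reads
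$$
\beta_1\bigl(1+\tfrac12c\beta_2\bigr)+\beta_2\bigl(1+\tfrac12c\beta_1\bigr)=f_1 .
$$
Both brackets exceed $\frac12$. So if $\beta_1\beta_2>0$, then $|\beta_1|+|\beta_2|\le2|f_1|$. In all cases, therefore,
\begin{equation}\label{sign}
e\le-\det B+C .
\end{equation}
Also $\beta_1^2+\beta_2^2=(f_1-c\beta_1\beta_2)^2-2\beta_1\beta_2$, which gives the first inequality in \eqref{Bbound}.

Let $\chi\ge0$ be a Lipschitz function supported inside the collar. Multiply \eqref{C1} by $\chi^2$, integrate by parts, and use \eqref{sign}:
$$
\int e\chi^2\le C\int\bigl(1+\sqrt e+|y|e\bigr)\bigl(\chi^2+\chi|\nabla\chi|\bigr).
$$
This constant $C$ does not grow when $\delta$ decreases, so we may assume $C\delta\le\frac14$. Then the term $|y|e\chi^2$ is absorbed by the left side. Applying Young's inequality to the other terms, we get
\begin{equation}\label{cacc}
\int e\chi^2\le C\int\bigl(\chi^2+|\nabla\chi|^2+y^2e|\nabla\chi|^2\bigr).
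\end{equation}

For $\delta/2\le|y|\le\delta$, equation \eqref{G} and the formula $cB=h/\sqrt a-P$ give $e\le C(1+|h|)$. By Lemma~\ref{L1}, the integral of $e$ over this region is bounded. Taking $\chi=1$ for $|y|\le\delta/2$ in \eqref{cacc}, we obtain the second inequality in \eqref{Bbound}.

Finally, let $\chi$ equal $1$ on $U_\varrho$ and $0$ outside the concentric disc $U_{\sqrt\varrho}$, and let it be affine in the logarithm of the radius in between. Then $\int|\nabla\chi|^2\le C/|\log\varrho|$ and $|y||\nabla\chi|\le2/|\log\varrho|$. So \eqref{cacc} and \eqref{Bbound} yield \eqref{noconc}.
\end{proof}

\begin{lemma}\label{Apriori}
There is $\theta>0$, independent of $r$ and $s$, such that after a motion $\|r\|_{C^{2,\theta}}\le C$.
\end{lemma}

\begin{proof}
{\bf Step 1: $h$ is bounded.}
Outside the strips $|y|<\delta/2$ this follows from Lemmas~\ref{L1} and~\ref{Heinz}, applied to $m=h/\sqrt\kappa$ on discs of a fixed radius.

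At a point with $0<|y|=d\le\delta/2$, take the disc of radius $d/4$ and rescale it to unit size. Since $y\Lambda$ is smooth, the rescaled coefficients in \eqref{cod0} are bounded in $C^\infty$ on the doubled disc, uniformly in $d$. By \eqref{Bbound},
$$
|h|\le C(1+|y||B|)\le C(1+y^2e),
$$
so the mean value of $\tr m$ over the disc is at most $C(1+\int e)\le C$. Lemma~\ref{Heinz} applies again. Hence $|h|\le C$ on $Q$. In view of \eqref{gauss}, $C^{-1}\le h\le C$, and the same holds for $W$ on the collars.

{\bf Step 2: $B$ is bounded.}
Step 1 gives $|y||B|\le C$, hence $|y|\sqrt e\le C$. So \eqref{Bbound} improves to $|B|^2\le C(1+e)$. Equations \eqref{C1}, \eqref{C2} and the derivatives of \eqref{G} give
\begin{equation}\label{ell}
|\curl B|+|[\pa_kB,W]|\le C(1+|B|^2).
\end{equation}

Let $M$ be the maximum of $|B|$ on the collar, attained at $q$, and suppose that $M$ is large. Then $|y(q)|\le C/M$. By \eqref{ell}, the matrix $M^{-1}B(q+\xi/M)$, $|\xi|\le1$, satisfies the hypotheses of Lemma~\ref{Hold} with constants independent of $M$. Hence $|B|\ge M/2$ on a disc of radius $1/(CM)$ about $q$, and the integral of $e$ over this disc is at least $C^{-1}$.

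This disc lies in a disc of radius $C/M$ centered on $\D$. For large $M$ we get a contradiction with \eqref{noconc}. So $|B|\le C$.

{\bf Step 3: conclusion.}
By \eqref{ell} and Lemma~\ref{Hold}, $B$ is bounded in $C^\theta$ for $|y|\le\delta/2$. Outside the strips $|y|<\delta/4$, the same lemma applies to $T=h$, because $\curl h$ and $[\pa_kh,h]=\pa_k\kappa$ are bounded there. Thus the linear systems \eqref{frame0} and \eqref{frame1} have coefficients bounded in $C^\theta$ on regions that cover $Q$. On the overlaps, the two frames are related by bounded matrices with bounded inverses.

Apply a motion so that, at one fixed point outside the collars, $r$ vanishes and the frame $(r_1,r_2,N)$ is bounded. Integration along paths bounds the frames everywhere. The same systems then bound $r_{ij}$ in $C^\theta$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{Main}
A smooth metric on the sphere is induced on an ovaloid in $\R^3_1$ if and only if it is of convex type. The ovaloid is unique up to a motion, and it is real analytic if the metric is.
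\end{theorem}

\begin{proof}
Necessity, uniqueness and analyticity were proved in Theorem~\ref{Nec} and Lemmas~\ref{Uniq} and~\ref{Reg}.

Let $g$ be of convex type. By Lemmas~\ref{NoClosed}--\ref{Path}, it is joined to $g_0$ by a path $g_s$ of metrics of convex type. The set of $s$ for which $g_s$ is induced on an ovaloid contains $0$, and it is open by Lemma~\ref{Open}.

Let $s_n\to s$ with $s_n$ in this set. By Lemma~\ref{Apriori}, after motions a subsequence of the corresponding ovaloids converges in $C^2$ to a map $r\in C^{2,\theta}$. This map induces $g_s$ and satisfies $\det h=\kappa>0$. By Lemma~\ref{Reg}, it is an ovaloid. So the set is closed, and it contains $s=1$.
\end{proof}

We note two consequences.

\begin{itemize}
\item
{\it A metric is conformal to the metric of an ovaloid if and only if it satisfies {\rm(A)} and has no closed isotropic leaf in $L$.} This follows from Theorem~\ref{Main} and Lemmas~\ref{NoClosed} and~\ref{Path}.

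\item
Follow an $X$-leaf from $\D_0$ to $\D_1$, and then a $Y$-leaf back. This defines a diffeomorphism of $\D_0$, for which a Poncelet-type theorem holds on ellipsoids \cite{GKT}. On general ovaloids there is no restriction: {\it every orientation preserving circle diffeomorphism occurs, up to smooth conjugacy.}

Indeed, write $g_0=a(dx-k\,dy)(dx+k\,dy)$ in $L$, with $k>0$. In the first factor, replace $k$ by another positive function that equals $k$ near $\D$. This changes the isotopy $x=\Phi_y(x_0)$ traced by the $X$-leaves. Its endpoint $\Phi_1$ can be prescribed, because adding many full turns to an isotopy makes its velocity positive. Now apply the first consequence.
\end{itemize}

\section{Global properties of geodesics}\label{S4}

Let $g$ be of convex type, with adapted coordinates $(x,y)$. In this section geodesics are nonconstant, naturally parametrized, and maximal in $Q\setminus\D$.

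Fix a parabolic point, say $q_0=(0,0)\in\D_0$. We recall the family of geodesics outgoing from it \cite{Rem09,Rem15}. Substitute $y=\pm\sigma^2$ and $dx/dy=\sigma\mu$ in the equation of unparametrized geodesics. The only singular Christoffel symbols are $\Gamma^2_{22}$ and $\Gamma^2_{11}$, and both $\Gamma^2_{22}-\frac1{2y}$ and $y\Gamma^2_{11}$ are smooth. So the equation becomes a regular system for $x(\sigma),\mu(\sigma)$. Its solutions with $x(0)=0$ are the geodesics
$$
\gamma^\pm_\alpha\colon\quad x=\alpha\sigma^3+O(\sigma^4),\quad y=\pm\sigma^2,\qquad\sigma>0,\ \ \alpha\in\R,
$$
which depend smoothly on $\alpha$. Let $\lambda$ be the value at $q_0$ of the function in \eqref{uv}. The geodesic $\gamma^+_\alpha$ is timelike for $|\alpha|<\lambda$, isotropic for $|\alpha|=\lambda$, and spacelike for $|\alpha|>\lambda$.

Call a geodesic ray {\it trapped} if it stays in a compact subset of $Q\setminus\D$.

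\begin{lemma}\label{Trap}
A ray that is not trapped reaches a point of $\D$ in finite time. This happens whenever the ray has a point in a collar with $d|y|/dt\le0$. A trapped ray lies in $L$, is spacelike, and has bounded velocity.
\end{lemma}

\begin{proof}
Suppose that $d|y|/dt\le0$ at a point of a collar. By \eqref{conc}, from then on $|y|$ is decreasing and strictly concave, so the ray exists only for a finite time. Since $g(\dot\gamma,\dot\gamma)$ is constant, $|\dot x|\le C(1+|\dot y|)$. Thus the ray has an endpoint, which lies on $\D$ by maximality. If there is no such point in a collar, the ray is trapped.

The discs contain no trapped rays, because geodesics of $Q_\eps$ are minimizing. On a timelike or isotropic geodesic, $y$ is monotone and $|dx/dy|\le C$, so the geodesic joins $\D_0$ and $\D_1$. If a trapped spacelike ray had unbounded velocity, its directions would accumulate at an isotropic direction. By continuous dependence of unparametrized geodesics on initial data, it would then follow an isotropic geodesic out of its compact set.
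\end{proof}

The functions $u,v$ are global coordinates on the universal covering of $L$, and the lines $u=\mathrm{const}$ are connected. By \eqref{null}, $\varphi_{uv}>0$. For a unit spacelike geodesic with $\dot u>0$, put $w=-\log\dot u$. The equations $\ddot u+2\varphi_u\dot u^2=0$ and $e^{2\varphi}\dot u\dot v=1$ become
\begin{equation}\label{coop}
\frac{dv}{du}=e^{2w-2\varphi(u,v)},\qquad\frac{dw}{du}=2\varphi_u(u,v).
\end{equation}
Call two distinct solutions {\it ordered} if they can be numbered so that $v_1\le v_2$ and $w_1\le w_2$ at some $u$.

\begin{lemma}\label{Order}
Two ordered solutions cannot both be trapped as $u$ increases. In particular, distinct trapped solutions never meet.
\end{lemma}

\begin{proof}
The differences $V=v_2-v_1$ and $Z=w_2-w_1$ satisfy a linear system
$$
V'=k_0V+k_1Z,\qquad Z'=k_2V,\qquad k_1,k_2>0 .
$$
So for larger $u$ both are positive, and $Z$ increases.

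Suppose that both solutions are trapped. By Lemma~\ref{Trap}, they exist for all large $u$, the functions $V,Z,k_0$ are bounded, and $k_1,k_2$ are bounded away from zero. The second equation gives $\int^\infty V\,du<\infty$. The first then gives $V\to\infty$, a contradiction.
\end{proof}

\begin{theorem}\label{Geod}
Let $g$ be of convex type, or equivalently, the metric of an ovaloid.

1. Every geodesic in a Riemannian disc reaches $\D$ in finite time in both directions.

2. The belt $L$ contains exactly one closed geodesic $E$, which is simple and spacelike. In each direction, any other geodesic in $L$ either reaches $\D$ in finite time or winds onto $E$. The latter happens in at most one direction.

3. There are numbers $\alpha_-<-\lambda$ and $\alpha_+>\lambda$, depending on $q_0$, such that the geodesics outgoing from $q_0$ behave as in Table~1.
\end{theorem}

\begin{table}[h]
\begin{tabular}{|c|c|c|l|}
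\hline
Geodesic&Range of $\alpha$&Type&Behavior\\
\hline
$\gamma^-_\alpha$&$\alpha\in\R$&spacelike&returns to $\D_0$\\
$\gamma^+_\alpha$&$|\alpha|<\lambda$&timelike&reaches $\D_1$\\
$\gamma^+_\alpha$&$|\alpha|=\lambda$&isotropic&reaches $\D_1$\\
$\gamma^+_\alpha$&$|\alpha|>\lambda$, $\alpha_-<\alpha<\alpha_+$&spacelike&reaches $\D_1$\\
$\gamma^+_\alpha$&$\alpha=\alpha_\pm$&spacelike&winds onto $E$\\
$\gamma^+_\alpha$&$\alpha\notin[\alpha_-,\alpha_+]$&spacelike&returns to $\D_0$\\
\hline
\end{tabular}
\medskip
\caption{The geodesics from a parabolic point of an ovaloid.}
\end{table}

\begin{proof}
The first statement is contained in Lemma~\ref{Trap}.

Let $I_j$ be the set of $\alpha$ for which $\gamma^+_\alpha$ ends on $\D_j$. By Lemma~\ref{Trap}, both sets are open, and $[-\lambda,\lambda]\subset I_1$. We claim that $I_0$ contains all $\alpha$ with $|\alpha|$ large. Give $\gamma^+_\alpha$ unit speed and put $\zeta=-c\dot y^2=a\dot x^2-1$. At $q_0$ this function has the limit $\lambda^2/(\alpha^2-\lambda^2)$. As long as $\dot y>0$ in a thin collar, the geodesic equations and the estimate $c_x=O(y)$ give
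$$
\frac{d\zeta}{dy}=c_x\dot x\dot y-a_y\dot x^2=-\bigl(a_y+O(\sqrt y)\bigr)\dot x^2\le-C^{-1},
$$
uniformly in $\alpha$. For large $|\alpha|$, therefore, $\dot y$ vanishes inside the collar, and $\alpha\in I_0$.

By connectedness, $\gamma^+_\alpha$ is trapped for some $\alpha=\alpha_+>\lambda$. For any $\alpha>\lambda$, formula \eqref{uv} shows that at $q_0$
$$
\frac vu\to k,\qquad w\to\varphi(q_0)+\tfrac12\log k,\qquad\text{where}\quad k=\frac{\alpha+\lambda}{\alpha-\lambda}.
$$
So any two of these geodesics are ordered, and $\alpha_+$ is unique by Lemma~\ref{Order}. It follows that $(\lambda,\alpha_+)\subset I_1$ and $(\alpha_+,\infty)\subset I_0$. Reversing $x$ gives $\alpha_-$.

Now let $v(u)$ be any trapped solution of \eqref{coop}. Its translates $v(u+2\pi n)-2\pi n$ are also trapped solutions. By Lemma~\ref{Order}, any two of them coincide or are disjoint, so they form a monotone sequence. By Lemma~\ref{Trap}, this sequence converges, together with the corresponding functions $w$, to a solution invariant under the translation. The limit projects to a simple closed geodesic, and the ray either lies on it or winds onto it. The same holds for rays with $\dot u<0$.

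For two distinct trapped solutions, $v_2-v_1$ has constant sign, so $w_2-w_1$ is strictly monotone. This difference cannot be periodic, hence the closed geodesic $E$ is unique. Nor can it tend to zero at both ends, hence no other geodesic winds onto $E$ in both directions.
\end{proof}

\end{document}
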